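# Endoscopic transfer preserves depth and wild inertia parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Waldspurger proved that endoscopic transfer commutes with the depth-zero projector when $p$ is large compared with both the group and the ramification index of the base field. We consider any tame group, with $p$ odd and prime to the order of its Weyl group. We prove that transfer commutes with the projectors of all depths. More precisely, it preserves the restriction of the Fargues–Scholze parameter to wild inertia. For classical groups we prove the statement on depth for every odd $p$.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with Weil group $W_F$ and wild inertia group $P_F$. Let $G$ be a connected reductive $F$-group with absolute Weyl group $W$. We call $G$ *tame* if it splits over a tamely ramified extension. Let $R(G)$ be the complex span of the irreducible characters of $G(F)$. Let $e_r$ be the projection onto the span of those of depth $r$.

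Let $(G',\mathcal G',s)$ be an endoscopic datum. Fix auxiliary data [MW, I.2.1]: a central extension $G_1'$ of $G'$ by an induced torus $C_1$, and an embedding $\hat\xi_1:\mathcal G'\to{}^LG'_1$. They determine a character $\lambda_1$ of $C_1(F)$. As in [W2], we take these data unitary and *tame*: $G_1'$ is tame and $\hat\xi_1(1\rtimes w)=1\rtimes w$ for $w\in P_F$.

Arthur [A] constructed the transfer $\operatorname{Trans}:R(G_1')^{st}_{\lambda_1}\to R(G)$ of stable virtual characters. For strongly regular $\gamma$,
$$|D^G(\gamma)|^{1/2}\operatorname{Trans}\Theta'(\gamma)=\sum_{\gamma'}\Delta(\gamma_1',\gamma)\,|D^{G'}(\gamma')|^{1/2}\,\Theta'(\gamma'_1).\tag{1}$$
Here $\gamma'$ runs over the stable classes matching $\gamma$, and $\gamma_1'$ lifts $\gamma'$. Transfer factors are taken without $\Delta_{IV}$.

### Previous results

* Waldspurger [W2] proved that $e_0$ preserves stability and commutes with transfer. He assumes $p\ge(2+e(F/\mathbb Q_p))N$, where $G$ and all the groups $G'$, $G_1'$ embed in $GL_N$.
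* Bezrukavnikov–Kazhdan–Varshavsky [BKV] proved stability of the depth projectors as distributions. Bhattacharya–Li [BL] did the same for the projectors attached to positive-depth Moy–Prasad types of split groups. Both restrict $p$ in positive depth.
* Hansen [Han] proved that Fargues–Scholze excursion operators respect stability and transfer between extended pure inner forms. Kazhdan–Varshavsky [KV2] gave an endoscopic decomposition, on $G$ itself, of elliptic Fargues–Scholze packets.
* For tame $G$ with $p\nmid|W|$, Dat–Fintzen [DF] decomposed the category of smooth representations by wild parameters. Cotner–Feng [CF] computed Fargues–Scholze parameters on inertia.

To my knowledge, positive-depth compatibility with a proper endoscopic group was known only in special cases. These include regular supercuspidal packets for large $p$ [FKS]. They also include cases of classical groups, through the classical local Langlands correspondence: see [O], [BHS], and [CF] combined with [DHKZ].

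### New results

For an irreducible representation $\pi$, let $\phi_\pi$ be the conjugacy class of the restriction to $P_F$ of its Fargues–Scholze parameter [FS]. Let $e_\phi$ be the projection of $R(G)$ onto the span of the characters with $\phi_\pi=\phi$. We write $\phi'\mapsto\phi$ for the map induced by $\hat G'\subset\hat G$.

**Theorem A.** *Suppose that $p$ is odd, $G$ is tame and $p\nmid|W|$.*

1. *If $G$ is quasi-split, every $e_\phi$ preserves $R(G)^{st}$.*
2. *For every endoscopic datum and every $\phi$,*
$$e_\phi\circ\operatorname{Trans}=\operatorname{Trans}\circ\sum_{\phi'\mapsto\phi}e_{\phi'}.$$
3. *In particular, $e_r\circ\operatorname{Trans}=\operatorname{Trans}\circ\, e_r$ for every $r\ge0$.*

**Theorem B.** *Let $p$ be odd and $r\geq0$. Then $e_r$ preserves stability and commutes with transfer in the following cases.*

1. *On all of $R(G_1')^{st}_{\lambda_1}$, when $G$ is $Sp(V)$, $SO(V)$ or $U(V)$ for a space $V$ over $F$ or over a quadratic extension.*
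2. *On the subspace of elliptic virtual characters, when the datum is elliptic, $G$ is tame with anisotropic centre, and $p$ is good and prime to $|\pi_0(Z(G))|\cdot|\pi_1(G_{\rm der})|$.*

Parts 2 and 3 of Theorem A are the main new results. Part 1 also follows from [Han]; we reprove it on the way. Waldspurger's hypothesis implies that of Theorem A, and his transfer theorem is the case $r=0$. Our hypotheses do not involve the ramification of $F$. For classical groups, Theorem B also removes the dependence on the rank.

Theorem B fails for $p=2$. Take $G=SL_2$ and let $G'$ be the norm-one torus of a ramified quadratic extension $E/F$. The trivial character transfers to the difference of the two constituents of $\operatorname{Ind}(\omega_{E/F})$, and these have positive depth.

The $e_\phi$ are Bernstein idempotents, and stable characters separate stable orbital integrals [A]. So Theorem A implies that if $f$ and $f'$ match, then so do $e_\phi f$ and $\sum_{\phi'\mapsto\phi} e_{\phi'}f'$. This is Haines's transfer conjecture [Hai], in ordinary endoscopy, for functions of the wild parameter. We do not treat tame inertia or Frobenius.

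As in [W2], we localize characters at $p'$-elements. We then grade test functions on the topologically unipotent set, first by depth (§3) and then by wild parameter (§4). Both gradings can be described by Fourier transforms, which commute with transfer (§5). This use of the Fourier transform follows [BKV].

## 2. Conventions and quoted results

### Hypotheses

We use two hypotheses on a group.

* **(G)** $p$ is odd, the group is tame, and $X^*/\mathbb Z\Psi$ and $X_*/\mathbb Z\Psi^\vee$ have no $p$-torsion for any set of roots $\Psi$.
* **(W)** $p$ is odd, the group is tame, and $p\nmid|W|$.

The torsion condition means that $p$ is good and prime to $|\pi_0(Z(G))|\cdot|\pi_1(G_{\rm der})|$ [Her]. Thus (W) implies (G). Both conditions on root data pass to endoscopic groups, to connected reductive subgroups of maximal rank, and to central extensions by tori. Under (W), all maximal tori are tame.

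Under (G), centralizers of semisimple elements of $G$ or $\hat G$ have component groups of order prime to $p$. This has two consequences.

First, the map $P_F\to\pi_0(Z_{\hat G}(s))$ defined by $\mathcal G'$ is trivial. So $G'$ is tame and $1\rtimes P_F\subset\mathcal G'$. Tame auxiliary data then exist. Indeed, for tame $G_1'$, any $\hat\xi_1$ gives an equivariant homomorphism $P_F\to Z(\hat G'_1)$. This extends to a cocycle because $W_F\to W_F/P_F$ splits, and we twist by its inverse.

Second, if $\epsilon\in G(F)$ has finite order prime to $p$, then its connected centralizer $G_\epsilon$ is tame. Indeed, $P_F$ acts on the characters of a maximal torus of $G_\epsilon$ through $\operatorname{Stab}_W(\epsilon)$, hence through the Weyl group of $G_\epsilon$.

### Notation

The letter $J$ denotes a group satisfying (G), with roots $\Phi_J$, Lie algebra $\mathfrak j$ and extended building $\mathcal B(J)$. All filtrations, including those over extensions, are indexed by the valuation $v$ of $F$. Fix an additive character $\psi$ trivial on $\mathfrak p_F$ but not on $\mathcal O_F$. Then $\mathfrak j^*_{x,-r}$ is the annihilator of $\mathfrak j_{x,r+}$. For fixed $s$ and $y$ near $x$,
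$$\mathfrak j_{x,s+}\subset\mathfrak j_{y,s+}\subset\mathfrak j_{y,s}\subset\mathfrak j_{x,s},\tag{2}$$
and likewise for the groups.

For a tame reductive subgroup $M$ of maximal rank we embed $\mathcal B(M)\subset\mathcal B(J)$ and $\mathfrak m^*\subset\mathfrak j^*$, compatibly with filtrations. If $E/F$ is tame Galois, pro-$p$ groups filtered by semilinear vector spaces over the residue field are cohomologically trivial. We use this to descend product decompositions from $E$ to $F$.

For $Z\in\mathfrak j^*$, choose a maximal torus $T$ with $Z_{ss}\in\mathfrak t^*$ and put
$$d(Z)=\min_{\lambda\in X_*(T)}v(Z_{ss}(d\lambda)),\qquad\rho(Z)=\max(0,-d(Z)).$$
The function $\rho$ is locally constant. Its values lie in a discrete set depending only on the rank, so we may use induction on depth. Write $h_\alpha=d\alpha^\vee$.

Let $J_{tu}$ and $\mathfrak j_{tn}$ be the sets of topologically unipotent and topologically nilpotent rational elements. Let $I(\mathfrak j)$ be $C_c^\infty(\mathfrak j)$ modulo the functions whose regular semisimple orbital integrals vanish. By Harish-Chandra this is the space of coinvariants. So the Fourier transform $\hat f(Z)=\int f(Y)\psi(Z(Y))\,dY$ identifies $I(\mathfrak j)$ with $I(\mathfrak j^*)$. The support of a class means the support of its orbital integrals.

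### Endoscopy

For an endoscopic group $H$ of $J$, put $f^H(Y')=\sum_Y\Delta_J(Y',Y)O_Y(f)$, with normalized orbital integrals. For $J=H$ this is the stable orbital integral. We carry the definition to the duals by compatible invariant forms. We use the following results.

**(T1)** [W1], [N]. Each $f^H$ equals $(f')^H$ for some $f'\in I(\mathfrak h)$. Then $(\hat f)^H=c\,(\widehat{f'})^H$, with $c\ne0$ independent of $f$. In particular, the Fourier transform is defined and bijective on stable orbital integrals.

**(T2)** [LS2, Theorem 1.6.A]. Suppose an admissible isomorphism of maximal tori sends $\epsilon$ to $\epsilon'$, with $H_{\epsilon'}$ quasi-split. It makes $H_{\epsilon'}$ an endoscopic group of $J_\epsilon$. Near $(\epsilon',\epsilon)$, the ratio $\Delta_J/\Delta_{J_\epsilon}$ is a nonzero constant, independent of the tori. The Lie algebra version follows by the exponential and homogeneity.

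**(T3)** [LS1]. Since $p$ is odd, we can choose $\chi$-data that are trivial on principal units and satisfy $\chi_\alpha^4=1$. Along a fixed admissible isomorphism $\iota$ of maximal tori,
$$\Delta(\iota Y,Y)=c_\iota\prod_\alpha\chi_\alpha(d\alpha(Y)),\qquad\Delta(\gamma_1',\gamma)=c_\iota'\,\mu_\iota(\gamma_1')\prod_\alpha\chi_\alpha(\alpha(\gamma)-1).$$
The products run over Galois orbits of roots outside the endoscopic group, and $\mu_\iota$ is the character $\Delta_{III_2}$.

**(T4)** [Ko]. In a quasi-split group or its Lie algebra, every semisimple element is stably conjugate to one with quasi-split connected centralizer. Maximal tori transfer to quasi-split inner forms.

## 3. Logarithms and depth

This section assumes only (G).

### Logarithms

We use quasi-logarithms as in [KV1], chosen compatibly for a group and its endoscopic groups.

There is a Weyl-invariant $P=\sum n_\chi\chi\in\mathbb Z[X^*]$ such that $Q=\sum n_\chi\,\chi\otimes\chi$ is perfect on $X_*\otimes\mathbb Z_p$. To see this, note that we may multiply all $\chi$ by an integer prime to $p$, so we may localize at $p$. Then $X_*$ is the fibre product of the coweight lattice and the free module $X_*/\mathbb Z\Phi_J^\vee$ over their common quotient $\pi_1(J_{\rm ad})$. A suitable basis of the free module reduces us to a product of a torus, groups $GL_n$, and simple groups for which $p$ is very good. Use the standard representation in classical types and the adjoint representation in exceptional types.

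Such a $P$ is the character of a virtual representation $\tau$ of the split model over $\mathbb Z_p$. Its trace form extends $Q$ and pairs opposite root vectors to $Q(\alpha^\vee,\alpha^\vee)/2$. This is a unit, since $Q(\alpha^\vee,\cdot)=\frac12Q(\alpha^\vee,\alpha^\vee)\alpha$. So the trace form is perfect, and
$$Q(\ell_P(g),Y)=\operatorname{tr}\big((\tau(g)-1)\,d\tau(Y)\big)$$
defines an integral equivariant morphism $\ell_P$ to the Lie algebra. It vanishes at $1$, where its differential is the identity.

A *logarithm* is an $F$-morphism $\ell:J\to\mathfrak j$ of the form $\sum c_i\ell_{P_i}$, with $c_i\in\mathcal O_{\bar F}$ and $\sum c_i=1$. Logarithms exist. Take a tame Galois splitting field $E$ and $c\in\mathcal O_E$ of trace one, and put $\ell=\sum_\sigma\sigma(c)\ell_{\sigma P}$.

A logarithm is determined by its restriction to the abstract Cartan, which is Weyl- and Galois-equivariant. Hence the same $c_i,P_i$ define logarithms on inner forms, endoscopic groups and reductive subgroups of maximal rank. These agree on corresponding tori. We always use such compatible logarithms.

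**Lemma 3.1.** *Let $u\in J_{tu}$ fix $x\in\mathcal B(J)$. Let $A_u$ be the differential at $1$ of $k\mapsto\ell(uk)$.*

(a) *We have $u\in J_{x,0}$, and there are points $y$ arbitrarily near $x$ with $uJ_{x,0+}\subset J_{y,0+}$.*

(b) *The map $A_u$ commutes with the centralizer of $u$ and maps each $\mathfrak j_{x,s}$ onto itself. For $r>0$ we have $\ell(uJ_{x,r})=\ell(u)+\mathfrak j_{x,r}$ and*
$$\ell(uk)\equiv\ell(u)+A_u\ell(k)\pmod{\mathfrak j_{x,2r}}\qquad(k\in J_{x,r}).$$
*If $u\in J_{x,t}$ with $t>0$, then $(A_u-1)\mathfrak j_{x,s}\subset\mathfrak j_{x,s+t}$.*

(c) *The map $\ell:J_{tu}\to\mathfrak j_{tn}$ is a homeomorphism carrying Haar measure to Haar measure.*

(d) *If $u$ is regular semisimple, then $d\alpha(\ell(u))/(\alpha(u)-1)$ is a principal unit for each root $\alpha$.*

*Proof.* (a) By (G), the inertia coinvariants of $\pi_1(J)$ have no $p$-torsion. So $u$ has trivial Kottwitz invariant and lies in $J_{x,0}$. Its reduction lies in the unipotent radical of a rational Borel subgroup. Take $y$ in the corresponding alcove.

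(b) Extend scalars to a valued field over which $x$ defines a Chevalley model. On this model $\ell$ is integral, and the congruence filtrations induce the filtrations at $x$. Taylor's formula gives the congruences. The function $g\mapsto\det A_g$ is an integral class function with value one at the identity, so $\det A_u$ is a unit. Successive approximation shows that $\ell$ maps $uJ_{x,r}$ bijectively onto $\ell(u)+\mathfrak j_{x,r}$.

(c) By (a) and (b), only bijectivity remains. Suppose $\ell(u_1)=\ell(u_2)=Y$ with $u_i\in J_{x_i,0+}$. Then $Y\in\mathfrak j_{x,0+}$ along the segment $[x_1,x_2]$. Its unique preimage in $J_{x,0+}$ is locally constant in $x$, by (2). Thus $u_1=u_2$.

The image is open and invariant. By Hensel's lemma on maximal tori, it contains the semisimple elements of $\mathfrak j_{tn}$. The closure of every orbit contains its semisimple part, so $\ell$ is onto.

(d) On a maximal torus, $d\alpha\circ\ell$ is an integral Laurent polynomial that changes sign under $s_\alpha$. As $p$ is odd, it is divisible by $\alpha-1$. The quotient has value one at the identity. ∎

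We identify $J_{tu}$ with $\mathfrak j_{tn}$. Write $I(J)\subset I(\mathfrak j)$ for the classes supported on this set. For quasi-split $H$, write $SI(H)$ for the space of stable orbital integrals of elements of $I(H)$.

### The grading by depth

**Lemma 3.2.** *Let $Z\in\mathfrak j^*_{x,s}$ and $\Xi=Z+\mathfrak j^*_{x,s+}$. Either $d=s$ throughout $\Xi$, or $d>s$ throughout $\Xi$. In the second case there are points $y$ arbitrarily near $x$, fixed by the stabilizer of $(x,\Xi)$, such that $\Xi\subset\mathfrak j^*_{y,s+}$.*

We call $\Xi$ *nondegenerate* in the first case.

*Proof.* After adding a multiple of $p$ to $P$, we may take $\tau$ to be an actual representation on a free module $V$. Over a tame Galois splitting field $E$, identify $\mathfrak j^*=\mathfrak j\subset\mathfrak{gl}(V)$. Then $d$ is the least valuation of an eigenvalue.

The point $x$ defines an $\mathbb R/v(E^\times)$-grading of the reductions $\bar V$ and $\bar{\mathfrak j}$. Here $\bar{\mathfrak j}_s=\mathfrak j(E)_{x,s}/\mathfrak j(E)_{x,s+}$, and $\bar{\mathfrak j}_0$ is the Lie algebra of the reductive quotient $\mathsf J_x$ over $E$. We have $d(Z)\ge s$, with strict inequality exactly when $\bar Z$ is nilpotent. This proves the dichotomy.

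Suppose $\bar Z$ is nilpotent. We use Richardson's tangent space argument. The graded decomposition $\mathfrak{gl}(\bar V)=\bar{\mathfrak j}\oplus\bar{\mathfrak j}^\perp$ gives
$$[\mathfrak{gl}(\bar V),Y]\cap\bar{\mathfrak j}_s=[\bar{\mathfrak j}_0,Y]\qquad(Y\in\bar{\mathfrak j}_s).$$
So every $\mathsf J_x$-orbit in $(GL(\bar V)\cdot\bar Z)\cap\bar{\mathfrak j}_s$ is open. This intersection contains the connected set $\mathbb G_m\bar Z$, which therefore lies in one orbit. Hence $\bar Z$ is unstable.

By the Hilbert–Mumford–Kempf criterion, a rational cocharacter contracts $\bar Z$. Moving $x$ slightly in that direction shows that, for some $\delta>0$, the set
$$\{y\in\mathcal B(J,E):\Xi\subset\mathfrak j^*(E)_{y,s+\delta}\}$$
is nonempty. It is closed and convex. Its point $y_0$ nearest to $x$ is fixed by $\operatorname{Gal}(E/F)$ and by the stabilizer of $(x,\Xi)$. By tame descent, $y_0\in\mathcal B(J)$. If $y_0=x$, take $y=x$. Otherwise every $y\in(x,y_0]$ works, because the filtration level of an element is a concave function of $y$. ∎

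For $r>0$ and $Z\in\mathfrak j^*_{x,-r}$, the function $\chi_Z=\psi\circ Z\circ\ell$ is a character of $J_{x,r/2+}$. Given $u\in J_{tu}$ fixing $x$, let $f_{u,Z}$ be the function supported on $uJ_{x,r}$ with $f_{u,Z}(uk)=\chi_Z(k)^{-1}$.

Call $f_{u,Z}$ *basic of depth $r$* if $Z+\mathfrak j^*_{x,(-r)+}$ is nondegenerate and $u$-stable. The *basic functions of depth zero* are the $1_{uJ_{x,0+}}$. Let $I(J)_r$ consist of the $f\in I(J)$ such that $\hat f$ is supported in $\{\rho=r\}$.

The next result is a homogeneity statement in the spirit of [D]. Its proof adapts the argument of Moy and Prasad for minimal $K$-types.

**Proposition 3.3.**

(a) *For $r>0$, the Fourier transform of a basic $f_{u,Z}$ is supported on a nondegenerate $u$-stable coset of $\mathfrak j^*_{x,(-r)+}$.*

(b) *We have $I(J)=\bigoplus_{r\ge0}I(J)_r$, and $I(J)_r$ is spanned by the basic functions of depth $r$.*

(c) *For $r>0$, the space $I(J)_{<r}=\bigoplus_{r'<r}I(J)_{r'}$ is spanned by the $1_{uJ_{y,r}}$ with $y\in\mathcal B(J)$ and $u\in J_{y,0+}$.*

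*Proof.* (a) By Lemma 3.1(b), the support is the coset of $Z'=Z\circ A_u^{-1}$. This coset is $u$-stable. If it were degenerate, Lemma 3.2 would give a point $y$ fixed by $u$ with $Z'\in\mathfrak j^*_{y,(-r)+}$. Then $Z=Z'\circ A_u$ would lie in the same lattice, contradicting $d(Z)=-r$.

(b) Basic functions of depth $r$ lie in $I(J)_r$. For $r>0$ this is (a), and for $r=0$ their Fourier transforms are supported in $\mathfrak j^*_{x,0}$. So it suffices to show that basic functions span $I(J)$.

Let $\mathcal V_r\subset I(J)$ be the span of all $1_{uJ_{x,r+}}$ with $u\in J_{tu}$ fixing $x$. These spaces increase with $r$ and exhaust $I(J)$. The space $\mathcal V_0$ is spanned by basic functions.

For $r>0$, the function $1_{uJ_{x,r+}}$ is a combination of the $f_{u,Z}$. There are three cases.

* The coset of $Z$ is not $u$-stable. Conjugation by a suitable element of $J_{x,r}$ multiplies $f_{u,Z}$ by a scalar different from one. So its class is zero.
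* The coset is $u$-stable and nondegenerate. Then $f_{u,Z}$ is basic.
* The coset is $u$-stable and degenerate. Choose $y$ as in Lemma 3.2, with $J_{y,r}\subset J_{x,r}\subset J_{y,0+}$. Then $\chi_Z$ is trivial on $J_{y,r}$, so $f_{u,Z}\in\mathcal V_{r'}$ for some $r'<r$.

Next fix $r\ge0$. Each $x_0$ has a neighbourhood on which $J_{x,0}\subset J_{x_0,0}$ and $J_{x,(r+\delta)+}\supset J_{x_0,r+}$, for some $\delta>0$. Since $J(F)$ acts cocompactly on the building, $\mathcal V_{r+\delta}=\mathcal V_r$ for small $\delta$.

Suppose some $\mathcal V_r$ is not in the span of the basic functions, and let $r_0$ be the infimum of such $r$. By the three cases, $\mathcal V_{r_0}$ is in that span. Hence so is $\mathcal V_{r_0+\delta}$, a contradiction.

(c) These functions have Fourier transforms supported in $\mathfrak j^*_{y,(-r)+}$. Conversely, given $1_{uJ_{x,r'+}}$ with $r'<r$, choose $y$ by Lemma 3.1(a) so near $x$ that $J_{y,r}\subset J_{x,r'+}$. ∎

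Matching elements have the same value of $\rho$. So (T1) gives the following.

**Corollary 3.4.** *Let $SI(H)_r$ be the image of $I(H)_r$. Then $SI(H)=\bigoplus_rSI(H)_r$, and $f\mapsto f^H$ sends $I(J)_r$ into $SI(H)_r$.*

## 4. Wild parameters

Sections 4 and 5 assume (W).

### Types

We recall the characters of Yu [Y], also used in [DF], in a form that does not require a Howe factorization.

Consider triples $(T,\theta,x)$, where $T\subset J$ is a maximal torus, $\theta$ is a character of $T(F)_{0+}$, and $x\in\mathcal B(T)\subset\mathcal B(J)$. Let $\phi_\theta:P_F\to\hat T$ be the restriction of the Langlands parameter of any extension of $\theta$ to $T(F)$. Its Weyl orbit is the *parameter* of the triple. It determines the depth of $\theta$, which we call the depth of the parameter.

Let $E$ be a tame Galois splitting field of $T$. Let $r_\alpha$ be the depth of $\theta\circ\operatorname{Nm}_{E/F}\circ\alpha^\vee$ on $E^\times_{0+}$. By (G), $r_{i\alpha+j\beta}\le\max(r_\alpha,r_\beta)$. Put
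$$K_E=\langle T(E)_{0+},\,U_\alpha(E)_{x,r_\alpha/2+}\rangle,\qquad\tilde K_E=\langle T(E)_0,\,U_\alpha(E)_{x,r_\alpha/2}\rangle,$$
and $T^\flat=\prod_\alpha\alpha^\vee(E^\times_{r_\alpha+})$. Let $K$ and $\tilde K$ be the groups of $F$-points.

The commutator relations show that $\tilde K_E$ normalizes $K_E$. They also show that taking the torus component is a $\tilde K_E$-invariant homomorphism $K_E\to T(E)_{0+}/T^\flat$. By (G), $T^\flat$ is filtered by semilinear spaces spanned by coroots. So the Galois invariants of the target are $T(F)_{0+}/\operatorname{Nm}(T^\flat)$. Thus $\theta$ defines a character $\hat\theta$ of $K$, normalized by $\tilde K$.

We call $(K,\hat\theta)$ the *type* of the triple. Its intersection with a connected reductive subgroup $M\supset T$ is the type $(K^M,\hat\theta)$ of the same triple for $M$.

A *test function* of the triple is a function $uk\mapsto\hat\theta(k)^{-1}$ supported on $uK$, where $u\in\tilde K\cap J_{tu}$. Let $I(J)_\phi$ be the span of the test functions of all triples with parameter $\phi$.

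### Good elements

A semisimple $X\in\mathfrak j^*$ is *good of depth $r>0$* if $d(X)=-r$ and each $X(h_\alpha)$ is zero or has valuation $-r$. Let $M$ be its centralizer. Write $\mathfrak j=\mathfrak m\oplus\mathfrak q$, where $\mathfrak q$ is the sum of the other root spaces, and set
$$B_X=\{Z\in\mathfrak m^*:d(Z-X)>-r\}.$$

Every $Z$ with $d(Z)=-r$ lies in some $B_X$. Indeed, let $Z_{ss}\in\mathfrak t^*$, and let $S$ be the stabilizer in the Weyl group of $Z_{ss}$ modulo $\mathfrak t^*(\bar F)_{(-r)+}$. Since $p\nmid|S|$, the average of $Z_{ss}$ over $S$ is a suitable $X$. The group $S$ is the stabilizer of this average, so it is generated by reflections.

Consequently, whenever $Z\in B_X$, the group $S$ is the Weyl group of $M$. So $Z$ determines $M$ and $B_X$, and

$$\text{an element of }J(\bar F)\text{ carrying a point of }B_X\text{ into }B_X\text{ lies in }M(\bar F).\tag{3}$$

The set $\{\rho>0\}$ is therefore a disjoint union of open sets $J(F)\cdot B_X\simeq J(F)\times^{M(F)}B_X$. Restriction of orbital integrals identifies the classes in $I(\mathfrak j^*)$ supported on $J(F)\cdot B_X$ with the classes in $I(\mathfrak m^*)$ supported on $B_X$. We call this *descent*. By (3):

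**(D)** If a function is invariant under a compact open subgroup $\mathcal K$ and supported in $\mathcal K\cdot B_X$, its descent is a positive multiple of its restriction to $B_X$.

For $x\in\mathcal B(M)$, define Yu's groups
$$J_x^+=\ell^{-1}(\mathfrak m_{x,r}+\mathfrak q_{x,r/2+}),\qquad J_x^\sharp=\ell^{-1}(\mathfrak m_{x,r}+\mathfrak q_{x,r/2}).$$
Versions of the next lemma appear in [KM] and [Y].

**Lemma 4.1.** *If $x\in\mathcal B(J)$ and $Z\in B_X\cap\mathfrak j^*_{x,-r}$, then $x\in\mathcal B(M)$, $Z+\mathfrak m^*_{x,(-r)+}\subset B_X$, and*
$$Z+\mathfrak j^*_{x,(-r)+}=J_{x,0+}\cdot(Z+\mathfrak m^*_{x,(-r)+}),$$
$$Z+\mathfrak m^*_{x,0}+\mathfrak q^*_{x,-r/2}=J_x^\sharp\cdot(Z+\mathfrak m^*_{x,0}).$$

*Proof.* Over a tame splitting field $E$, choose a parabolic subgroup $MU$. Write $x=nx'$ with $n\in U(E)$ and $x'\in\mathcal B(M,E)$. The $\mathfrak m^*$-component of $n^{-1}Z$ is $Z$, so $Z\in\mathfrak m^*_{x',-r}$.

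The map $Y\mapsto\operatorname{ad}^*(Y)Z$ sends $\mathfrak q_{x',s}$ into $\mathfrak q^*_{x',s-r}$. Its determinant is $\pm\prod_{\alpha\notin\Phi_M}Z_{ss}(h_\alpha)$, of valuation $-r\dim\mathfrak q$. So it is a bijection between these lattices for every $s$.

Filter $U$ by the heights of the weights of $Z(M)^\circ$. If $Y$ is the leading term of $n$, the leading term of $n^{-1}Z-Z$ is $-\operatorname{ad}^*(Y)Z$. Hence $Y\in\mathfrak q_{x',0}$, and we can remove it by multiplying $n$ on the right by an element fixing $x'$. By induction, $x=x'$.

The inclusion follows from Lemma 3.2 applied to $Z-X$. In each equality, the left side is stable under the indicated group. A $\mathfrak q^*$-component of level $t$ is moved to a higher level by conjugating with $\ell^{-1}(Y)$ for a suitable $Y\in\mathfrak q_{x,t+r}$. Successive approximation proves both equalities. ∎

Regard $X$ as a linear form on the Lie algebra of $M^{\rm ab}=M/M_{\rm der}$. Choose a character $\eta$ of $M^{\rm ab}(F)_{0+}$ of depth $r$, represented by $X$ on $M^{\rm ab}(F)_r$. View it as a function on $M_{tu}$. It equals $\chi_X$ on every $M_{x,r}$. Twisting a triple for $M$ by $\eta$ multiplies $\hat\theta$ by $\eta$ and does not change its groups.

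Now let $(T,\theta,x)$ have depth $r>0$. Represent $\theta|_{T(F)_r}$ by an element of $\mathfrak t^*_{-r}$. By averaging as above, we may take a good element $X$. We have $r_\alpha=r$ exactly when $v(X(h_\alpha))=-r$. Thus $\Phi_M=\{\alpha:r_\alpha<r\}$, and the definitions give
$$K=K^MJ_x^+,\qquad\hat\theta|_{J_x^+}=\chi_X,\qquad J_x^\sharp\subset\tilde K.\tag{4}$$

### The grading by parameters

The next lemma is also part of the theory in [DF]. We include a short proof.

**Lemma 4.2.** *Two types contained in the same irreducible representation have the same parameter.*

*Proof.* After conjugating one of them, the types $(K_i,\hat\theta_i)$ agree on $K_1\cap K_2$. We show by induction on the larger depth that this forces the parameters to agree. The case of two depth-zero types is clear.

If the depth $r_i$ is positive, take $X_i$ as in (4) and put $\Lambda_i=\ell(J^+_{x_i})$. If $r_i=0$, put $X_i=0$ and $\Lambda_i=\mathfrak j_{x_i,0+}$. The characters $\psi\circ X_i$ agree on $\Lambda_1\cap\Lambda_2$. So there is
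$$Z\in(X_1+\Lambda_1^\perp)\cap(X_2+\Lambda_2^\perp).$$
Then $r_1=\rho(Z)=r_2$.

By Lemma 4.1, we can conjugate the $i$-th triple by an element of $J^\sharp_{x_i}$ so that $Z\in B_{X_i}$. By (4), this does not change its type. Now $M_1=M_2$ and $B_{X_1}=B_{X_2}$. Intersect both types with $M_1$ and twist by $\eta^{-1}$. This lowers both depths, and induction applies. ∎

If $\operatorname{tr}\pi$ is nonzero on a test function, then $\pi$ contains the corresponding type. So each irreducible character is nonzero on at most one $I(J)_\phi$. By Kazhdan's density theorem [Ka], the sum of the $I(J)_\phi$ is direct.

Let $X$ be good of depth $r$. Let $I(M)_X$ consist of the $g\in I(M)$ with $\hat g$ supported in $B_X$. Define $\operatorname{ind}_Xg\in I(\mathfrak j)$ as the class whose Fourier transform is supported in $J(F)\cdot B_X$ and has descent $\hat g$.

**Proposition 4.3.**

(a) *We have $I(M)_X=\eta^{-1}I(M)_{<r}$.*

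(b) *The space $I(J)_r$ is contained in the sum of the images of the maps $\operatorname{ind}_X$, for $X$ good of depth $r$.*

(c) *Let $g$ be a test function on $M$ of a triple $(T,\theta,x)$ such that $\eta^{-1}\theta$ has depth less than $r$. Then $g\in I(M)_X$, and $\operatorname{ind}_Xg$ is a combination of test functions on $J$ of the same triple.*

(d) *For every $r\ge0$, $I(J)_r$ is the direct sum of the $I(J)_\phi$ with $\phi$ of depth $r$. The maps $\operatorname{ind}_X$ respect parameters.*

*Proof.* (a) Translation of Fourier transforms gives $I(M)_X=(\psi\circ X\circ\ell)^{-1}I(M)_{<r}$. By Lemma 3.1(b), the class function $\eta/(\psi\circ X\circ\ell)$ is constant on each coset $uM_{y,r}$ with $u\in M_{y,0+}$. Apply Proposition 3.3(c).

(b) Let $f$ be basic, supported on $uJ_{x,r}$. Its Fourier transform is supported on a nondegenerate $u$-stable coset $Z+\mathfrak j^*_{x,(-r)+}$. Choose $X$ with $Z\in B_X$. By Lemma 4.1, $x\in\mathcal B(M)$ and $kuZ\in B_X$ for some $k\in J_{x,0+}$. By (3), $m=ku$ belongs to $M_{tu}$.

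Replace $f$ by its average under conjugation by $J_{x,0+}$. It is then supported in $\ell(m)+\mathfrak j_{x,0+}$. By Lemma 4.1 and (D), the descent of $\hat f$ is a multiple of $\hat f|_{\mathfrak m^*}$. This restriction is the Fourier transform of
$$g(Y)=\int_{\mathfrak q}f(Y+Y')\,dY'.$$
The function $g$ is supported in $\ell(m)+\mathfrak m_{x,0+}\subset\mathfrak m_{tn}$. So $g\in I(M)_X$, and $f$ is a multiple of $\operatorname{ind}_Xg$.

(c) By Lemma 3.1(a), choose $y\in\mathcal B(M)$ such that $g$ is supported in $M_{y,0+}$ and (2) holds for $s=0,r/2,r$. The function $g$ transforms under $M_{y,r}$ by $\chi_X^{-1}$. So we can define $f$, supported in $M_{y,0+}J_y^+$, by
$$f(mk)=g(m)\chi_X(k)^{-1}\qquad(m\in M_{y,0+},\ k\in J_y^+).$$

By (2) and (4), we have $K=K^M(J_x^+\cap J_y^+)$ and $J_y^+\subset J_x^\sharp$. Hence $f$ transforms on the right under $K$ by $\hat\theta^{-1}$, and its support lies in $\tilde K\cap J_{y,0+}$. Thus $f$ is a combination of test functions.

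For $m\in M_{y,0+}$, the map $A_m$ commutes with $Z(M)$, so it preserves $\mathfrak m$ and $\mathfrak q$. It acts trivially on $\mathfrak m_{y,r}/\mathfrak m_{y,r+}$. Lemma 3.1(b) now shows that, as a function on $\mathfrak m\oplus\mathfrak q$,
$$f=g\otimes1_{\mathfrak q_{y,r/2+}},\qquad\text{so}\qquad\hat f=c\,\hat g\otimes1_{\mathfrak q^*_{y,-r/2}}.$$
The function $\hat g$ is supported in $X+\mathfrak m^*_{y,(-r)+}$ and is invariant under $\mathfrak m^*_{y,0}$. By Lemma 4.1, (D) applies to $\hat f$ with $\mathcal K=J_y^\sharp$. Thus $f$ is a nonzero multiple of $\operatorname{ind}_Xg$.

(d) The basic functions of depth zero are test functions with $\theta=1$. Parts (a)–(c) and induction on $r$ show that $I(J)_r$ is contained in the stated sum. Since $I(J)=\bigoplus_rI(J)_r$ and the sum of all $I(J)_\phi$ is direct, equality holds. The last assertion is (c). ∎

## 5. Transfer on the topologically unipotent set

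**Theorem 5.1.** *Let $H$ be an endoscopic group of $J$, and let $SI(H)_{\phi'}$ be the image of $I(H)_{\phi'}$. Then $SI(H)=\bigoplus_{\phi'}SI(H)_{\phi'}$. The map $f\mapsto f^H$ sends $I(J)_\phi$ into $\bigoplus_{\phi'\mapsto\phi}SI(H)_{\phi'}$.*

*Proof.* By Corollary 3.4 and Proposition 4.3(d), we may work at one depth $r$. We use induction on $r$, for all pairs $(J,H)$ of a given rank. There is only one parameter of depth zero, so let $r>0$.

Consider good elements $X'\in\mathfrak h^*$ of depth $r$ whose centralizer $N$ is quasi-split. By (T4), the sets $B_{X'}$ meet every regular stable class with $\rho=r$.

*Step 1: descent of the transfer factor.* Let $X\in\mathfrak j^*$ be good of depth $r$, with centralizer $M$. Suppose an admissible isomorphism $\iota$ sends some regular element of $B_X$ into $B_{X'}$. Then $\iota X$ is good, has centralizer $N$, and defines the same set $B_{X'}$. So we may assume $X'=\iota X$. By (T2), $N$ is an endoscopic group of $M$.

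The stabilizer of $X$ modulo $\mathfrak t^*(\bar F)_{(-r)+}$ is the Weyl group of $M$. Hence elements of $B_X$ and $B_{X'}$ match for $(J,H)$ exactly when they match for $(M,N)$.

For regular $Z\in B_X$ and $\alpha\notin\Phi_M$, the ratio $Z(h_\alpha)/X(h_\alpha)$ is a principal unit. So by (T3), $\Delta_J/\Delta_M$ is constant on $B_X$ along each pair of tori. Letting $Z$ tend to $X$ and using (T2), we see that the constant does not depend on the tori.

*Step 2: a restriction map.* For $\Sigma\in SI(H)_r$, let $\operatorname{res}_{X'}\Sigma$ be the stable orbital integral on $\mathfrak n$ whose Fourier transform is $\hat\Sigma|_{B_{X'}}$, extended by zero. Step 1 and (T1) give
$$\operatorname{res}_{X'}\big((\operatorname{ind}_Xg)^H\big)=c\,g^N\qquad(g\in I(M)_X).\tag{5}$$
The right side is to be read as zero if no elements of $B_X$ and $B_{X'}$ match.

For $J=H$, this computation and Proposition 4.3(b) show that $\operatorname{res}_{X'}$ is well defined. It takes values in the image $SI(N)_{X'}$ of $I(N)_{X'}$. The maps $\operatorname{res}_{X'}$ are jointly injective on $SI(H)_r$.

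*Step 3: induction.* By Proposition 4.3(a), $SI(N)_{X'}$ is a twist of $SI(N)_{<r}$. By induction it is graded by the parameters of $N$.

In the situation of Step 1, pull $\eta$ back along the natural map $N\to M^{\rm ab}$. Then $(\eta g)^N=\eta g^N$, and $\eta g$ has depth less than $r$. By induction, $g\mapsto g^N$ respects parameters.

By Proposition 4.3, $I(J)_\phi$ is spanned by elements $\operatorname{ind}_Xg$ with $g$ homogeneous of parameter mapping to $\phi$. So (5) shows that, for $f\in I(J)_\phi$, every parameter occurring in $\operatorname{res}_{X'}(f^H)$ maps to $\phi$.

Apply this first with $J=H$. Joint injectivity shows that the sum of the $SI(H)_{\phi'}$ is direct, and the maps $\operatorname{res}_{X'}$ respect this grading. For general $J$, the components of $f^H$ with $\phi'\not\mapsto\phi$ are then killed by every $\operatorname{res}_{X'}$. So they vanish. ∎

## 6. Descent of characters and transfer factors

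Assume that $G$ satisfies (G). Following [W2], call a semisimple $\epsilon\in G(F)$ a *$p'$-element* if each eigenvalue of $\operatorname{Ad}\epsilon$ of absolute value one is a root of unity of order prime to $p$. We also require $J=G_\epsilon$ to be tame.

Every compact element has a topological Jordan decomposition $\epsilon u$, with $\epsilon$ a $p'$-element of finite order and $u\in J_{tu}$.

Under (W), every strongly regular $\gamma$ has a decomposition $\epsilon u$ with $\epsilon$ a $p'$-element and $u\in J_{tu}$. Indeed, split its centralizer by a tame Galois extension $E$ having a uniformizer with a prime-to-$p$ power in $F$. This uniformizer and the prime-to-$p$ roots of unity generate a Galois-stable complement to $E^\times_{0+}$ in $E^\times$. Decompose $\gamma$ accordingly.

For $\Theta\in R(G)$ and $f\in I(J)$, put
$$\Theta_\epsilon(f)=\int_{J_{tu}}\Theta(\epsilon u)f(u)\,du.$$
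The arguments below also show that these integrals converge.

**Lemma 6.1.** *Suppose $\operatorname{Ad}\epsilon$ has finite order prime to $p$. Let $\chi$ be a smooth character of an open pro-$p$ subgroup $K\subset G(F)$. Suppose $(K,\chi)$ is normalized by $\epsilon$ and by $u\in J_{tu}$. For $(\pi,V)$ of finite length, and with measure of total mass one,*
$$\operatorname{tr}(\epsilon u\mid V^{K,\chi})=\int_{K\cap J}\Theta_\pi(\epsilon uk)\chi(k)^{-1}\,dk.$$

*Proof.* The left side is the corresponding mean over $K$. Put $\mathcal K=\langle u\rangle K$, a pro-$p$ group. Its $\epsilon$-fixed subgroup is $\mathcal K\cap J$, because $p\nmid|\pi_0(Z_G(\epsilon))|$.

The map $\mathcal K\times\mathcal K^\epsilon\to\epsilon\mathcal K$, $(a,b)\mapsto a\epsilon ba^{-1}$, preserves the probability measures. It suffices to check this in finite quotients, whose formation commutes with taking $\epsilon$-fixed points. There, by Schur–Zassenhaus, the $p'$-part of each element of $\epsilon\mathcal K$ is conjugate to $\epsilon$. So each fibre is a $\mathcal K^\epsilon$-torsor.

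Apply this to the integrable, $\mathcal K$-invariant function $\epsilon uk\mapsto\Theta_\pi(\epsilon uk)\chi(k)^{-1}$ on $\epsilon uK$. ∎

Under (W), every irreducible $\pi$ contains a type. This follows from Proposition 4.3(d), since $\Theta_\pi$ is nonzero near $1$. From now on, let $\phi_\pi$ denote the parameter of that type, which is unique by Lemma 4.2. We check below that this agrees with the definition in §1.

**Proposition 6.2.** *Let $\pi$ be irreducible and let $\epsilon$ be a $p'$-element.*

(a) *If $\operatorname{Ad}\epsilon$ has finite order, then $\Theta_{\pi,\epsilon}$ vanishes on $I(J)_r$ unless $\pi$ has depth $r$.*

(b) *Under (W), $\Theta_{\pi,\epsilon}$ vanishes on $I(J)_\phi$ unless $\phi\mapsto\phi_\pi$.*

*Proof.* (a) Consider a basic function $f_{u,Z}$. The element $Z\in\mathfrak j^*\subset\mathfrak g^*$ defines a character of $G_{x,r}$ normalized by $\epsilon$ and $u$. If $\Theta_{\pi,\epsilon}(f_{u,Z})\neq0$, then $\pi$ contains this character, by Lemma 6.1. By Lemma 3.2 its coset contains no nilpotent element. So $\pi$ has depth $r$ [MP]. For $r=0$, use the trivial character of $G_{x,0+}$.

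(b) Let $LU$ be the parabolic subgroup contracted by $\epsilon$. Then $J=L_\epsilon$, and $\operatorname{Ad}\epsilon$ has finite order on $L$. By Casselman [C, Theorem 5.2], $\Theta_\pi(\epsilon u)$ is the character at $\epsilon u$ of the unnormalized Jacquet module $V_U$.

Suppose $\Theta_{\pi,\epsilon}$ is nonzero on a test function of $(T,\theta,x)$ supported on $uK^J$. The type $(K^L,\hat\theta)$ is normalized by $\epsilon\in T(F)$ and by $u$. By Lemma 6.1 it occurs in $V_U$.

Jacquet's argument now shows that $(K^G,\hat\theta)$ occurs in $V$. We have
$$K^G=(K^G\cap U)\,K^L\,(K^G\cap\bar U),$$
with $\hat\theta$ trivial on the outer factors. Lift a nonzero $(K^L,\hat\theta)$-eigenvector of $V_U$ to an eigenvector in $V$. Translate it by an element of $Z(L)(F)$ so that it is fixed by $K^G\cap\bar U$. Its projection to $V^{K^G,\hat\theta}$ is then its average over $K^G\cap U$, which has nonzero image in $V_U$. ∎

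Taking $\epsilon=1$ shows that $\pi$ and $\phi_\pi$ have the same depth. Jacquet's argument shows that $\phi_\pi$ is the image of $\phi_\sigma$, where $\sigma$ is the supercuspidal support of $\pi$.

**Comparison with Fargues–Scholze.** By [Fi], $\sigma$ comes from a Yu datum, with characters $\varphi_i$. So it contains the type of $(T,\theta,x)$, where $\theta=\prod\varphi_i|_{T(F)_{0+}}$ and $T$ is a torus attached to the datum. By [CF, Theorem 1.1.1], the Fargues–Scholze parameter of $\sigma$ agrees on inertia with the explicit parameter of the associated torus and character. On $P_F$ that parameter is $\phi_\theta$. Fargues–Scholze parameters are compatible with parabolic induction [FS, Theorem I.9.6]. Hence the two definitions of $\phi_\pi$ agree. This is our only use of [CF] and [FS].

**Lemma 6.3.** *Under (G), the characters $\mu_\iota$ in (T3) are trivial on topologically unipotent elements. In particular, $\lambda_1$ is trivial on $C_1(F)_{0+}$.*

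*Proof.* The torus need not be tame, so we argue on the dual side. Pin $\hat G'$ using a Chevalley system of $\hat G$. Let $\mathcal N$ be the group of $\mathbb Z$-points of the normalizer of $\hat T$ in $\hat G$. It is an extension of $W$ by $\hat T[2]$, and it contains the Tits lifts for both groups.

For $w\in W_F$, choose $m(w)\in\mathcal G'\cap(\mathcal N\rtimes w)$ preserving the Borel pair of $\hat G'$. It is unique up to $\hat T[2]$ and preserves the pinning up to signs. Write $\hat\xi_1(m(w))=b(w)\rtimes w$. Then $b^2$ is a cocycle in $Z(\hat G'_1)$, trivial on $P_F$.

The character $\mu_\iota^{\pm1}$ has as parameter the cocycle $a$ comparing the two Langlands–Shelstad embeddings of the dual torus. These embeddings are built from Tits lifts and from elements of $\hat T[4]$, because $\chi_\alpha^4=1$. So $a(w)$ is a Weyl conjugate of $b(w)$ times an element of $\hat T[4]$. Thus $a^4=b^4$.

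Consequently, for some $n$ prime to $p$, the cocycle $a^n$ takes values in $Z(\hat G_1')^\circ$ and is trivial on $P_F$. So $\mu_\iota^n$ factors through a depth-zero character of the tame torus $(G_1')^{\rm ab}$. The value of $\mu_\iota$ at a topologically unipotent element is thus both an $n$-th root of unity and a $p$-power root of unity. ∎

**Proposition 6.4.** *Let $\epsilon$ be a $p'$-element. Assume (W), or assume that $\epsilon$ has finite order. There are finitely many $p'$-elements $\epsilon_i'\in G'(F)$, with $H_i=G'_{\epsilon'_i}$ endoscopic for $J$, and constants $c_i$, such that*
$$(\operatorname{Trans}\Theta')_\epsilon(f)=\sum_ic_i\,\Theta_i'(f^{H_i})\tag{6}$$
*for all $f\in I(J)$ and $\Theta'\in R(G'_1)^{st}_{\lambda_1}$. Here $\Theta_i'$ is the stable distribution given by the function $u'\mapsto\Theta'(\epsilon'_{i,1}u_1')$, where $\epsilon'_{i,1}$ is a fixed lift of $\epsilon_i'$ and $u_1'$ is a topologically unipotent lift of $u'$.*

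*Proof.* We first group the terms of (1), as in [LS2]. Consider admissible isomorphisms $\iota$ from maximal tori of $J$ to maximal tori of $G'$, with $G'_{\iota\epsilon}$ quasi-split. Identify two of them if they differ by $J(\bar F)$ and by an element $h\in G'(\bar F)$ with $h^{-1}\sigma(h)\in G'_{\iota\epsilon}$ for all Galois elements $\sigma$. There are finitely many classes. Choose representatives $\iota_i$ and put $\epsilon_i'=\iota_i\epsilon$.

Let $\epsilon u$ be strongly regular. A stable class matching it determines one index $i$. By (T4), it has a representative $\epsilon_i'u'$ with $u'$ matching $u$ for $(J,H_i)$. The $H_i$-stable classes of such $u'$ form a torsor under the stabilizer of the double coset $H_i\iota_iJ$ in $\pi_0(Z_{G'}(\epsilon_i'))(F)$. The order of this group does not depend on $u$.

Next we compare the factors. If $\alpha(\epsilon)\ne1$, then $(\alpha(\epsilon u)-1)/(\alpha(\epsilon)-1)$ is a principal unit. Together with (T3), Lemma 3.1(d) and Lemma 6.3, this shows that
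$$\Delta(\epsilon'_{i,1}u_1',\epsilon u)\big/\Delta_J(\ell(u'),\ell(u))$$
is constant along each pair of tori. Near $u=1$ we may replace $\ell$ by $\log$, by (T3) and Lemma 3.1(d). So (T2) shows that the constant does not depend on the tori.

For the same reasons, the discriminants in (1) are constant multiples of those of $\ell(u)$ and $\ell(u')$. The Weyl integration formula now gives (6). ∎

## 7. Proofs of the theorems

### Proof of Theorem A

For a $p'$-element $\epsilon$, let $e_\phi$ act on $I(G_\epsilon)$ as the projection onto the parameters mapping to $\phi$. Proposition 6.2(b) says that
$$(e_\phi\Theta)_\epsilon=\Theta_\epsilon\circ e_\phi.\tag{7}$$

*Part 1.* Let $\Theta$ be stable. By (T4), each strongly regular stable class has a representative $\epsilon^*u^*$ with $H=G_{\epsilon^*}$ quasi-split. Any other representative inherits a decomposition $\epsilon u$, and $H$ is the quasi-split inner form of $J=G_\epsilon$.

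By the Weyl integration formula, $\Theta_{\epsilon^*}$ factors through $SI(H)$, and $\Theta_\epsilon(f)=\Theta_{\epsilon^*}(f^H)$. By (7) and Theorem 5.1, both statements also hold for $e_\phi\Theta$. Taking test functions supported near regular elements gives $e_\phi\Theta(\epsilon u)=e_\phi\Theta(\epsilon^*u^*)$. So $e_\phi\Theta$ is stable.

*Part 2.* Part 1 applies to $G_1'$. By Lemma 6.3, the parameters occurring in $R(G_1')_{\lambda_1}$ take values in $\hat G'$. Put $e'=\sum_{\phi'\mapsto\phi}e_{\phi'}$.

A triple for $H_i$ pulls back to its preimage in $G_1'$. The corresponding group $K$ surjects onto the one for $H_i$, because $C_1$ is tame. So (7) for $G'_1$ gives $(e'\Theta')_i=\Theta'_i\circ e_\phi$, where $e_\phi$ projects $SI(H_i)$ onto the parameters mapping to $\phi$. By (6), (7) and Theorem 5.1,
$$\begin{aligned}(e_\phi\operatorname{Trans}\Theta')_\epsilon(f)&=\sum_ic_i\,\Theta_i'\big((e_\phi f)^{H_i}\big)\\&=\sum_ic_i\,\Theta_i'\big(e_\phi(f^{H_i})\big)=(\operatorname{Trans}e'\Theta')_\epsilon(f).\end{aligned}$$
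Every strongly regular element has the form $\epsilon u$, so the two virtual characters are equal.

*Part 3.* The depth of $\pi$ is that of $\phi_\pi$, and $\phi'\mapsto\phi$ preserves depth. Sum part 2 over the parameters of depth $r$. ∎

### Proof of Theorem B

We use the following results of Arthur [A], recalled in [W2, §§6.2, 7.7, 7.10]. They hold for all $p$.

* An elliptic virtual character is determined by its values on elliptic elements. It is stable if these values are stably invariant.
* Stable virtual characters are spanned by those induced from unramified twists of stable elliptic ones.
* Transfer commutes with parabolic induction, and vanishes on characters induced from irrelevant Levi subgroups. For an elliptic datum it preserves ellipticity.

The projector $e_r$ commutes with parabolic induction [MP]. It preserves ellipticity, since each of Arthur's elliptic characters lies in one Bernstein component.

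*Case 2.* Repeat the proof of Theorem A with depths in place of parameters. Use Corollary 3.4 instead of Theorem 5.1, and Proposition 6.2(a) instead of 6.2(b). These need only (G). The argument then applies at all compact elements of $G(F)$, and at all elements of $G'_1(F)$ with compact image in $G'(F)$.

The centres of $G$ and $G'$ are anisotropic, so this includes all elliptic elements. Thus, for $\Theta'$ stable and elliptic, $e_r\Theta'$ is stable. The elliptic virtual characters $e_r\operatorname{Trans}\Theta'$ and $\operatorname{Trans}e_r\Theta'$ agree on elliptic elements, so they are equal.

*Case 1.* These groups satisfy (G) for every odd $p$. By Arthur's results, it suffices to treat stable elliptic characters for elliptic data of Levi subgroups. Such a Levi subgroup is a product of general linear groups, over $F$ or a quadratic extension, and a classical group $G_0$ with anisotropic centre. Its elliptic data are trivial on the general linear factors.

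A change of auxiliary data acts by twisting with a character of their fibre product [MW, I.2.5]. For tame data, this character is trivial on topologically unipotent elements by Lemma 6.3. So the twist preserves depth, and we may use product auxiliary data.

Transfer is then the identity on the general linear factors, tensored with the transfer for $G_0$. The depth of an external tensor product is the maximum of the depths of its factors. Case 2 for $G_0$ completes the proof. ∎
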